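\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bL}{\mathbb L}
\newcommand{\bP}{\mathbf P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\uD}{{\underline D}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\Gr}{\mathrm{Gr}}
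\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Pf}{\mathrm{Pf}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\Nilp}{\mathrm{Nilp}}
\newcommand{\Aut}{\mathrm{Aut}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Shv}{Shv}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Dmod}{Dmod}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\IndCoh}{IndCoh}

\title{Global relative Langlands duality for linear periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the global geometric conjecture of Ben-Zvi, Sakellaridis and Venkatesh for the tempered linear periods $X=GL_{p+q}/(GL_p\times GL_q)$, where $q=p$ or $q=p+1$. For every smooth projective complex curve, the de Rham geometric Langlands equivalence carries the period sheaf of $X$ to an $L$-sheaf pushed forward from symplectic local systems. The isomorphism holds over the entire stack of local systems, including the reducible ones. We deduce it from the corresponding statement for the Bump--Friedberg period, whose period sheaf we show to be an adic completion of its Whittaker expansion.
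\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Relative Langlands duality}
Let $G$ be a complex reductive group with dual group $\check G$. To a suitable spherical variety $X=G/K$, Ben-Zvi, Sakellaridis and Venkatesh \cite{BZSV} attach a graded Hamiltonian $\check G$-variety $\check M$ and two geometric conjectures. The local conjecture describes sheaves on the loop space of $X$ in terms of $\check M$. The global conjecture, which is our subject, is the sheaf-theoretic form of the identity between a period and an $L$-function.

Fix a smooth connected projective complex curve $C$ of genus $g$, and suppose that $\check M=T^*\check X$. The \emph{period sheaf} $\cP_X$ is the $!$-direct image of the constant sheaf along $\Bun_K\to\Bun_G$. Let $\Loc$ be the derived stack of de Rham $\check G$-local systems on $C$, and let $\Loc^{\check X}$ classify a local system with a flat section of the associated $\check X$-bundle. The \emph{$L$-sheaf} $\cL_{\check X}$ is the direct image of the dualizing complex along $\Loc^{\check X}\to\Loc$, projected to nilpotent singular support. The global conjecture \cite[Conjecture 12.1.1]{BZSV} asserts that the geometric Langlands equivalence \cite{AG,GLC}
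\[
\bL:\Dmod(\Bun_G)\cong\IndCoh_{\Nilp}(\Loc)
\]
takes $\cP_X$ to $\cL_{\check X}$, after explicit normalizations and a shearing by the grading of $\check X$.

Feng and Wang \cite{FW} prove this for the Tate period of $GL_1$. For the Hecke period of $GL_2$ they place the two sides in exact triangles and match the outer terms, leaving the comparison of the extension classes open. Suzuki \cite{Su} computes the image of the constant sheaf, which is the period sheaf of a point. Rankin--Selberg periods of individual cuspidal eigensheaves are treated by Lysenko \cite{Ly}, and the Gross--Prasad period is studied in \cite{CW}.

\subsection{Linear periods}
Take $G=GL_N$ and $K=GL_p\times GL_q$, where $N=p+q$ and $1\leq p\leq q$. The case $p=q$ is the period of Friedberg and Jacquet \cite{FJ}. Chen, Devalapurkar, Macerato and Nadler \cite{CDMN} have proved the local conjecture for these spaces. In the two tempered cases the dual variety is $T^*\check X$ with
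\[
\check X=
\begin{cases}
GL_{2p}/\Sp_{2p}\times\mathbb A^{2p},&q=p,\\
GL_{2p+1}/\Sp_{2p},&q=p+1;
\end{cases}
\]
see \cite[Section 3.1]{CDMN}. Our main result is the global conjecture in these cases.

\begin{theorem}[see Theorem \ref{main}]\label{intro main}
Let $q=p$ or $q=p+1$. For every curve $C$ there is an isomorphism in $\IndCoh_{\Nilp}(\Loc)$
\[
\bL\bigl(\cP_X[\dim\Bun_K]\bigr)\cong\cL_{\check X}^{\mathrm{sh}}[-(g-1)\dim\Sp_{2p}].
\]
\end{theorem}

For $q=p$, the shearing shifts by $[a]$ the summand of weight $a$ under dilation of $\mathbb A^{2p}$, where linear functions have weight $-1$. For $q=p+1$ it is trivial, and the theorem says that the constant sheaf of $\Bun_p\times\Bun_{p+1}$ and the dualizing complex of $\Loc_{\Sp_{2p}}$ have Langlands dual direct images. The normalization of $\bL$ is recalled in Section \ref{sect:GL}.

\subsection{The Bump--Friedberg period}
We obtain Theorem \ref{intro main} from a larger dual pair,
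\[
Y=G\times^K\mathbb A^q,\qquad \check Y=V=\bC^N\oplus\wedge^2\bC^N.
\]
It corresponds to the integral of Bump and Friedberg \cite{BF}, which represents the product of the standard and exterior square $L$-functions of a cusp form; see \cite{Li} for its behavior beyond the cuspidal spectrum. The two complex variables of the integral become a grading of $\cP_Y$ and $\cL_{\check Y}$ by $\bZ^2$. Put $\eta=1+p-q$.

\begin{theorem}[see Theorem \ref{main}]\label{intro BF}
Let $q=p$ or $q=p+1$. For every $d=(a,b)\in\bZ^2$ there is an isomorphism
\[
\bL\bigl(\cP^d_Y[\dim\Bun_K]\bigr)\cong\cL^d_{\check Y}[\eta a-(g-1)\dim\Sp_{2p}].
\]
\end{theorem}

The variety $X$ is the zero section of $Y$, while $\check X$ is the open subset of $\check Y$ where a Pfaffian does not vanish. We show that restricting to the former is dual to restricting to the latter. The case $N=2$ also yields the full statement for the Hecke period, see Remark \ref{hecke}.

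\subsection{Periods of Hecke eigensheaves}
Pairing with an eigensheaf gives a geometric version of the Friedberg--Jacquet theorem. Write $\iota_d:\Bun_K^d\to\Bun_G$ for the natural map from the component of $\Bun_K$ indexed by $d$.

\begin{corollary}[see Corollary \ref{eigen}]
Let $q=p$, and let $\Aut_\sigma$ be the Hecke eigensheaf of an irreducible local system $\sigma$ of rank $2p$. Then $R\Gamma(\Bun_K^d,\iota_d^!\Aut_\sigma)$ vanishes unless $\sigma$ is symplectic. In that case it is, up to a shift,
\[
\wedge^aH^1(C,\sigma)\otimes\Sym\bigl(H^1(C,\wedge^2\sigma)[-1]\oplus\bC[-2]\bigr),\qquad d=(a,b).
\]
\end{corollary}

The first factor, summed over $a$, is the counterpart of the central value of the standard $L$-function. The second is the counterpart of the residue of the exterior square $L$-function.

\subsection{Unfolding and completion}
Rankin--Selberg unfolding filters $\cP_Y$ by one generic term and $N$ degenerate terms. The degenerate terms do not contribute to the periods of cusp forms, but they and the extensions among them are part of the sheaf. We determine all of them at once from the generic term.

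Let $R=\mathcal O(V)$, and let $\fm\subset R$ be the ideal of the origin. Let $\cW$ be the Whittaker sheaf on $\Bun_G$, and let $V_C*$ be the Hecke functor of $V$ integrated over the curve. We construct an action of $R$ on a regrading $\bP$ of $\cP_Y$, by Hecke correspondences at one point, and prove the following statement, which does not involve the Langlands equivalence.

\begin{theorem}[see Theorem \ref{completion}]
There is an isomorphism of graded D-modules on $\Bun_G$
\[
\bP\cong\lim_k\ R/\fm^k\otimes_R\bigl(\Sym(V_C)*\cW\bigr)[\gamma],
\]
where $\gamma$ is an explicit integer.
\end{theorem}

The $L$-sheaf of $\check Y$ is the same completion of $\Sym(V_C)\otimes\omega_{\Loc}$, and Theorem \ref{intro BF} follows.

Several ingredients come from earlier work. The unfolding is that of \cite{BF}, carried out with the Whittaker functors of Gaitsgory \cite{Ga}. Feng and Wang \cite{FW} found, in their examples, that the generic term matches the local cohomology of the $L$-sheaf along the zero section. Recovering a complete module from its local cohomology is the duality of Greenlees and May \cite{GM}. The action of local Ext algebras on period sheaves is developed in \cite[Section 16]{BZSV} and \cite{LW}, and our cycles in $\Gr_K$ are suggested by the description of the Ext algebra in \cite[Section 4.1]{CDMN}. The proof does not use the local equivalence of \cite{CDMN}.

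\subsection{Non-tempered periods}
We do not treat $q>p+1$. There the $L$-sheaf involves a spectral Whittaker twist, and the estimate of Lemma \ref{inequality} fails. We also work only in the de Rham setting. From now on $N\geq2$, $p=\lfloor N/2\rfloor$ and $q=\lceil N/2\rceil$.

\section{Constructible side}

A sheaf on a stack is a complex of D-modules that is bounded and holonomic on every quasi-compact open substack. We write $\Shv$ for the dg category of sheaves. On ind-stacks defined by allowing poles, we consider sheaves supported where the poles have bounded order. Restrictions and stalks are $*$-pullbacks. For a function $\varphi$, the sheaf $\exp(\varphi)$ is the pullback of the exponential D-module, with stalks in degree zero.

\subsection{Representations and gradings}
Let $\check H=GL_N\times\mathbb G_m^2$ act on $V=\bC^N\oplus\wedge^2\bC^N$, the torus having weights $(1,0)$ and $(0,1)$ on the two summands. Littlewood's identities \cite[I.5, Examples]{Mac} give
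\begin{equation}\label{littlewood}
R=\bigoplus_\lambda (V^\lambda)^*,
\end{equation}
where $\lambda$ runs over partitions with at most $N$ parts and $V^\lambda$ is the irreducible representation of highest weight $\lambda$. The summand $(V^\lambda)^*$ has weight $-e(\lambda)$, where
\[
e(\lambda)=(\lambda_1-\lambda_2+\lambda_3-\cdots,\ \lambda_2+\lambda_4+\cdots).
\]
For $1\leq m\leq N$, let $\Lambda_m=\wedge^m(\bC^N)^*\subset R$ be the summand with $\lambda=(1^m)$, and put $e_m=e(1^m)$. Since $R$ is a multiplicity free domain, its highest weight vectors are the monomials in those of the $\Lambda_m$. We have $V^*=\Lambda_1\oplus\Lambda_2$. The line $\Lambda_N$ is spanned by the function $\Pf$ that sends $(v,w)$ to $w^p$ if $q=p$, and to $v\wedge w^p$ if $q=p+1$.

Let $\Rep$ denote finite-dimensional representations. Suppose $\Rep(GL_N)$ acts on an idempotent complete dg category. Then $\Rep(\check H)$ acts on the category $\mathcal C$ of its $\bZ^2$-graded objects, by $(W*\cF)^d=W*\cF^{d-e}$ for $W$ of weight $e$. An \emph{$R$-module structure} on $\cF\in\mathcal C$ is an exact $\Rep(\check H)$-linear functor
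\[
\Perf^{\check H}(R)\to\mathcal C,\qquad P\mapsto P\otimes_R\cF,
\]
taking $R$ to $\cF$. Call $\cF$ \emph{rigid} if $\Hom(W*\cF,\cF[i])=0$ for all $W\in\Rep(\check H)$ and $i<0$.

\begin{lemma}\label{rigid}
An $R$-module structure on a rigid object $\cF$ is the same as a morphism $\alpha:V^**\cF\to\cF$ in the homotopy category whose second iterate vanishes on $\wedge^2V^**\cF$. An isomorphism of rigid objects that commutes with $\alpha$ is an isomorphism of $R$-modules.
\end{lemma}
\begin{proof}
The category $\Perf^{\check H}(R)$ consists of bounded complexes in the additive category of the modules $W\otimes R$, so an exact functor on the former is an additive functor on the latter. By rigidity and adjunction, the mapping spaces between the objects $W*\cF$ are discrete. The assertions are therefore statements about modules over $\Sym(V^*)$ in an ordinary category, where they are clear.
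\end{proof}

\subsection{Moduli stacks and Hecke actions}\label{sect:stacks}
Choose a square root of the canonical bundle $\Omega$ of $C$, and put $\Omega_i=\Omega^{(N+1)/2-i}$. We view a $K$-bundle as a vector bundle $E$ with an involution $\theta$ whose eigenbundles $E_+$ and $E_-$ have ranks $q$ and $p$. Let $E^0=\bigoplus_{i=1}^N\Omega_i$, with $\theta=(-1)^{N-i}$ on $\Omega_i$. For $d=(a,b)$, the component $\Bun_K^d$ is defined by
\[
\deg E_+=\deg E^0_++a+b,\qquad \deg E_-=\deg E^0_-+b.
\]
In particular $\deg E=a+2b$.

Fix a point $x\in C$, and put $\epsilon_m=(-1)^{m-1}$. For a line bundle $L$, let $\cX_m(L)$ be the ind-stack of triples $(M,\theta,s)$, where
\begin{enumerate}
\item $M$ is a vector bundle of rank $m$ on $C$;
\item $\theta$ is an involution of $M$ over $C\setminus x$, with eigenvalues $+1$ and $-1$ of multiplicities $\lceil m/2\rceil$ and $\lfloor m/2\rfloor$;
\item $s:L\to M$ is a map over $C\setminus x$.
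\end{enumerate}
Write $\cX=\cX_N(\Omega_1)$. Let $\Bun^Y\subset\cX$ be the closed substack where $\theta$ and $s$ are regular at $x$ and $\theta s=\epsilon_Ns$, and let $\Bun^{Y,d}$ be the part over $\Bun_K^d$. The period sheaves $\cP_Y^d$ and $\cP_X^d$ are the $!$-direct images to $\Bun_G$ of the constant sheaves of $\Bun^{Y,d}$ and $\Bun_K^d$. The use of $\Omega_1$ ensures that no twist by a line bundle appears on the spectral side.

For an irreducible $W\in\Rep(GL_N)$, let $\IC_W$ be its Satake sheaf \cite{MV}, and let $|W|\in\bZ$ be its central character. We write $W*$ or $W_x*$ for the Hecke functor at $x$ with kernel
\[
\IC_W[-(N-1)|W|].
\]
The stalk of $W*\cF$ at $E$ is an integral of $\cF$ over modifications $E'$ of $E$, with the convention that $E'\subset E$ when $W$ is polynomial. These kernels have cohomology in even degrees, so fusion requires no correction of signs. If $\mathsf s$ is the autoequivalence that shifts by $[(N-1)\deg E]$, then $\mathsf s$ intertwines our Hecke functors with the usual ones, whose kernels are the $\IC_W$.

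The Hecke functors act on any stack classifying $E$ together with data over $C\setminus x$. By base change, they commute with $*$-pullback and $!$-direct image along maps that change only those data.

For polynomial $W$ we can also let the point of modification vary and push forward along $C$. This defines functors $W_C*$ on $\Bun_G$ and on the Drinfeld compactifications of Section \ref{sect:whit}, with restriction maps $W_C\to W_y$ for $y\in C$. The objects $W_C$ and $W_x$ generate a symmetric monoidal subcategory of $\Rep(GL_N)_{\mathrm{Ran}}$, which acts by fusion. In that category the graded object $\Sym(V_C)$ is an $R$-module, with $V^*$ acting by contraction against $V_C\to V_x$.

\subsection{The action of $R$}\label{sect:action}
Put $n(a,b)=-\eta a-(N-1)(a+2b)$. This is even, since $\eta+N-1=2p$. Define a graded sheaf $\delta$ on $\cX$ by
\[
\delta^d=\bC_{\Bun^{Y,d}}[n(d)],
\]
and let $\bP$ be its $!$-direct image to $\Bun_G$. Thus
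\begin{equation}\label{regrade}
\mathsf s\,\bP^d=\cP_Y^d[-\eta a].
\end{equation}

At a point $(E,\theta,s)$ of $\Bun^{Y,d}$, the $\theta$-stable modifications $E'$ of $E$ at $x$ form a copy of $\Gr_K\subset\Gr_G$. Let $\Gr_K^e$ be the component on which $(E',\theta)\in\Bun_K^{d+e}$. We index the orbits $\Gr_K^\mu$ by pairs of decreasing sequences $\mu=(\mu^+,\mu^-)\in\bZ^q\times\bZ^p$, where positive entries enlarge the lattice. Write $\Gr_G^\mu$ for the orbit in $\Gr_G$ containing $\Gr_K^\mu$.

\begin{lemma}\label{inequality}
If $\Gr_K^\mu\subset\Gr_K^{(a,b)}$, then
\[
\dim\Gr_G^\mu-2\dim\Gr_K^\mu\geq\eta a,
\]
with equality if and only if $\mu_1^+\geq\mu_1^-\geq\mu_2^+\geq\mu_2^-\geq\cdots$.
\end{lemma}
\begin{proof}
For $k\in\bZ$, let $u_k^\pm$ be the number of entries of $\mu^\pm$ that are at least $k$, and put $z_k=u_k^+-u_k^-$. Then
\begin{align*}
\dim\Gr_G^\mu&=\sum_k(u_k^++u_k^-)(N-u_k^+-u_k^-),\\
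\dim\Gr_K^\mu&=\sum_k\bigl(u_k^+(q-u_k^+)+u_k^-(p-u_k^-)\bigr).
\end{align*}
The left side of the inequality is therefore $\sum_kz_k(z_k-q+p)$. When $q=p$ we have $\sum_kz_k=a$. So in both cases the left side equals $\eta a+\sum_kz_k(z_k-1)$. The last sum is nonnegative. It vanishes exactly when every $z_k$ is $0$ or $1$, which is the interlacing condition.
\end{proof}

\begin{corollary}\label{delta rigid}
The graded sheaf $\delta$ is rigid, and a morphism $W*\delta\to\delta$ is determined by the maps it induces on stalks.
\end{corollary}
\begin{proof}
Let $W$ be irreducible of weight $-e$, where $e=(a,b)$. The stalk of $(W*\delta)^d[-n(d)]$ at a point of $\Bun^{Y,d}$ is
\begin{equation}\label{stalk}
R\Gamma_c\bigl(\{E'\in\Gr_K^e: s\text{ is regular in }E'\},\ \IC_W[-\eta a]\bigr).
\end{equation}
The orbit $\Gr_K^\mu$ contributes in degrees at most $2\dim\Gr_K^\mu-\dim\Gr_G^\mu+\eta a\leq0$. Morphisms from a constructible complex in nonpositive degrees to a constant sheaf vanish in negative degrees. In degree zero they are morphisms of ordinary sheaves.
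\end{proof}

For $W=\Lambda_m$, the integral \eqref{stalk} is over the variety $Z_m$ of $\theta$-stable subspaces of $E(x)/E$ with eigenspaces of dimensions $\lceil m/2\rceil$ and $\lfloor m/2\rfloor$. This is a product of two Grassmannians. By the equality case of Lemma \ref{inequality}, the coefficient sheaf is $\bC[2\dim Z_m]$. The trace map of this smooth proper family over $\Bun^Y$ defines
\[
\alpha_m:\Lambda_m*\delta\to\delta.
\]

\begin{proposition}\label{action}
The morphism $\alpha=\alpha_1+\alpha_2$ defines an $R$-module structure on $\delta$. For this structure, $\Lambda_m\subset R$ acts by a nonzero multiple of $\alpha_m$.
\end{proposition}
\begin{proof}
Let $W$ be a summand of weight $-e$ in a tensor power of $V^*$. The lattices in the support of $\IC_W$ contain $E$, so the condition on $s$ in \eqref{stalk} is empty. The degree zero cohomology of \eqref{stalk} is then a space $T(W)$ independent of the point. Restriction to $\Gr_K^e$ and projection to that degree give a natural map
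\[
\rho:W=H^*(\Gr_G,\IC_W)\to T(W).
\]
If $W=(V^\lambda)^*$, only orbits inside the open orbit of the support of $\IC_W$ can contribute to $T(W)$, and only if $\mu$ interlaces. This forces $\mu^+=(\lambda_1,\lambda_3,\ldots)$ and $\mu^-=(\lambda_2,\lambda_4,\ldots)$. Hence $\dim T(W)\leq1$, and $T(W)=0$ unless $e=e(\lambda)$.

The $k$-th iterate of $\alpha$ induces a functional $\tau_k$ on $T((V^*)^{\otimes k})$. Let $v_0=\tau_1\rho\in V$ be the vector given by integration over $Z_1$ and $Z_2$. We claim that
\begin{equation}\label{evaluation}
\tau_k\rho=v_0^{\otimes k}.
\end{equation}
Indeed, on $\Lambda_{m_1}\otimes\cdots\otimes\Lambda_{m_k}$ the left side is integration over the twisted product of the $Z_{m_i}$ in the convolution variety. When the $k$ points of modification move, both the convolution variety and this subvariety form smooth proper families. At distinct points they are products. Parallel transport in this family is the tensor structure of the fiber functor, so \eqref{evaluation} follows.

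We next compute $v_0=(v,w)$. For minuscule orbits, Schubert classes are weight vectors. The powers $h^0,\ldots,h^{N-1}$ of the hyperplane class form a weight basis of $\Lambda_1=H^*(\mathbb P^{N-1})$. Let $\mathbf e_0,\ldots,\mathbf e_{N-1}$ be the dual basis. Since $Z_1=\mathbb P^{q-1}$, we have $v=\mathbf e_{q-1}$. In the cohomology $\Lambda_2$ of the Grassmannian of planes, the vector $h^i\wedge h^j$, for $i<j$, is a nonzero multiple of the Schubert class
\[
\frac{\xi^j\zeta^i-\xi^i\zeta^j}{\xi-\zeta}=\sum_{l=i}^{j-1}\xi^l\zeta^{i+j-1-l},
\]
where $\xi,\zeta$ are the Chern roots of the dual tautological bundle. Its integral over $Z_2=\mathbb P^{q-1}\times\mathbb P^{p-1}$ is the coefficient of $\xi^{q-1}\zeta^{p-1}$. This is $1$ if $i+j=N-1$ and $i<p$, and is $0$ otherwise. Thus
\[
w=\sum_{i<p}c_i\,\mathbf e_i\wedge\mathbf e_{N-1-i},\qquad c_i\neq0.
\]
It follows that $v\neq0$ and $\Pf(v_0)\neq0$. These two conditions define the dense $GL_N$-orbit of $V$.

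Consequently evaluation at $v_0$ is nonzero on every summand of \eqref{littlewood}. View these summands as spaces of symmetric tensors. By \eqref{evaluation}, $\rho$ is nonzero on each of them, and so $\rho$ is surjective for every $W$ as above. Since $\tau_2\rho$ vanishes on $\wedge^2V^*$, the functional $\tau_2$ vanishes on $T(\wedge^2V^*)$. Corollary \ref{delta rigid} and Lemma \ref{rigid} now give the module structure. Finally, $\alpha_m$ and the action of $\Lambda_m$ both induce nonzero functionals on the line $T(\Lambda_m)$, so they are proportional.
\end{proof}

For an $R$-module $\cF$, write $\cF[\Pf^{-1}]$ for the colimit of $\cF\to\Lambda_N^**\cF\to(\Lambda_N^*)^{\otimes2}*\cF\to\cdots$.

\begin{corollary}\label{localize}
There is an isomorphism $\mathsf s\,\bP[\Pf^{-1}]^d\cong\cP_X^d[-\eta a]$.
\end{corollary}
\begin{proof}
The variety $Z_N$ is a point. The sheaf $((\Lambda_N^*)^{\otimes k}*\delta)^d$ is the restriction of $\delta^d$ to the closed substack where $s$ vanishes to order $k$ at $x$. By Proposition \ref{action}, the transition maps are nonzero multiples of the restriction maps. Over a quasi-compact open subset of $\Bun_G$, these substacks equal $\{s=0\}=\Bun_K^d$ for large $k$.
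\end{proof}

\subsection{Completeness}
Fix an auxiliary point $x'\neq x$.

\begin{lemma}\label{artin}
There is a constant $c_0$ such that, for all $W\in\Rep(GL_N)$ and $d=(a,b)$, the sheaf $\mathsf s(W*\bP^d)$ lies in perverse degrees at least $a+b+c_0$.
\end{lemma}
\begin{proof}
The determinant acts by an automorphism of $\Bun_G$, so we may assume $W=(\bC^N)^{\otimes k}$. We work over a quasi-compact open subset of $\Bun_G$. Let $\cX'=\cX_N(\Omega_1(-lx'))$. Let $\widetilde\cX$ classify a point $(E',\theta)$ of $\Bun_K^d$, a regular map $s:\Omega_1(-lx')\to E'$ with $\theta s=\epsilon_Ns$, and a chain of $k$ upper modifications of length one at $x$ leading from $E'$ to a bundle $E$ in our open subset. The bundles $E'$ form a bounded family. So for large $l$ the stack $\widetilde\cX$ is smooth, and by Riemann--Roch its dimension is
\[
(1-\eta)a+b+c_0+lq+k(N-1)
\]
for a constant $c_0$ depending only on $N$ and $g$.

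We claim that the proper map $\nu:\widetilde\cX\to\cX'$ recording $(E,\theta,s)$ is semismall. Consider a fiber of the projection from $\widetilde\cX\times_{\cX'}\widetilde\cX$ to the first triple $(E',\theta,s)$. It consists of chains of $2k$ minuscule modifications leading from $E'$ to a point of $\Gr_K^0$. Convolution in $\Gr_G$ is semismall, so the part lying over $\Gr_K^\mu$ has dimension at most
\[
\dim\Gr_K^\mu+k(N-1)-\tfrac12\dim\Gr_G^\mu.
\]
By Lemma \ref{inequality} this is at most $k(N-1)$. Hence the fiber product has dimension at most $\dim\widetilde\cX$, as claimed.

Thus $\nu_!\bC[\dim\widetilde\cX]$ is perverse. On its support, the condition that $s$ be regular at $x'$ is given locally by $lq$ equations. So its restriction to $\cX$ lies in perverse degrees at least $-lq$. The map $\cX\to\Bun_G$ is affine once the poles are bounded, so its $!$-direct image is left $t$-exact by Artin vanishing. By \eqref{regrade}, the sheaf in the lemma is the direct image of $\nu_!\bC[k(N-1)-\eta a]|_{\cX}$, and the bound follows.
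\end{proof}

\begin{proposition}\label{complete}
The map $\bP\to\lim_kR/\fm^k\otimes_R\bP$ is an isomorphism of graded objects of $\Dmod(\Bun_G)$.
\end{proposition}
\begin{proof}
The ideal $\fm^k$ has a finite resolution whose term in degree $-j$ is $W_j\otimes R$, where the weights $-(a',b')$ of $W_j$ satisfy $a'+b'=k+j$. By Lemma \ref{artin}, the sheaf $\mathsf s(\fm^k\otimes_R\bP)^d$ lies in perverse degrees at least $a+b+c_0+k$. Limits preserve lower bounds, so $\lim_k(\fm^k\otimes_R\bP)^d=0$.
\end{proof}

\subsection{Whittaker categories}\label{sect:whit}
We recall what we need from \cite{Ga} and \cite{FGV}. For $1\leq r\leq N$, let $\cQ_r$ classify a bundle $E$ of rank $N$ with nonzero maps
\[
\kappa_i:\Omega_1\otimes\cdots\otimes\Omega_i\to\wedge^iE,\qquad 1\leq i\leq r,
\]
which satisfy the Pl\"ucker relations and may have poles at $x$. Let $j:\cQ_r\to\cQ_r^{\ex}$ be the open embedding into the stack where $\kappa_r$ may be zero. Let $\varpi:\cQ_{r+1}^{\ex}\to\cQ_r$ forget $\kappa_{r+1}$. We write $\fp$ for all the projections to $\Bun_G$.

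A point of $\cQ_r$ amounts to a flag of subbundles $E_1\subset\cdots\subset E_r\subset E$ with isomorphisms $E_i/E_{i-1}\cong\Omega_i(D_i)$, for a sequence of divisors $\uD=(D_1,\ldots,D_r)$. Call $\uD$ \emph{dominant} if $D_1\leq\cdots\leq D_r$. For dominant $\uD$ and $r<N$, let $\cQ_\uD\subset\cQ^{\ex}_{r+1}$ be the locus with these divisors on which $\kappa_{r+1}$ comes from a regular map
\[
s:\Omega_{r+1}(D_r)\to E/E_r.
\]
For $i\leq r$, pulling back $E/E_{i-1}$ along $\Omega_{i+1}(D_i)\to E/E_i$ gives a class in
\[
\Ext^1(\Omega_{i+1}(D_i),\Omega_i(D_i))=\bC.
\]
Let $\ev$ be the sum of these classes. For $r=N$ we write $\Fl_\uD\subset\cQ_N$ for the stratum with divisors $\uD$, and define $\ev$ by summing over $i<N$.

\begin{theorem}[{\cite[Sections 4, 5 and 7]{Ga}}]\label{gaitsgory}
There are full subcategories $\Shv^W$ of sheaves on $\cQ_r$ and $\cQ_r^{\ex}$, containing all sheaves when $r=1$, with the following properties.
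\begin{enumerate}
\item They are preserved by $j^*$ and by the Hecke functors.
\item The functor $\varpi_!:\Shv^W(\cQ^{\ex}_{r+1})\to\Shv^W(\cQ_r)$ is an equivalence.
\item An object $\cF\in\Shv^W(\cQ^{\ex}_{r+1})$ has zero stalks outside the $\cQ_\uD$. On $\cQ_\uD$ it is the tensor product of $\exp(\ev)$ with the pullback of a functorially determined sheaf $\Phi_\uD(\cF)$ on the stack of pairs $(E/E_r,s)$.
\end{enumerate}
\end{theorem}

Similarly $\cF\in\Shv^W(\cQ_N)$ restricts to $\exp(\ev)\otimes\Phi_\uD(\cF)$ on $\Fl_\uD$, for a complex of vector spaces $\Phi_\uD(\cF)$. No poles are allowed in \cite{Ga}. Our stacks are the unions of the stacks there under $E\mapsto E(x)$, which is itself a Hecke modification. Stability under all Hecke functors follows from the case of the standard representation by taking summands of iterates.

Let $\Psi$ be the extension by zero of $\exp(\ev)$ from $\Fl_0$, and let $\cW=\fp_!\Psi$ be the Whittaker sheaf. For a finite set $S\subset C$ containing $x$, let $\cQ_S$ be the variant of $\cQ_N$ in which poles are allowed on $S$ and $\kappa_N$ is invertible outside $S$. The geometric Casselman--Shalika theorem reads as follows.

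\begin{theorem}[\cite{FGV}]\label{CS}
The sheaf $\Psi$ is also the $*$-extension from $\Fl_0$. The functor $W\mapsto W*\Psi$ identifies complexes of representations of $GL_N^S$ with Whittaker sheaves on $\cQ_S$. It takes $\bigotimes_{y\in S}V^{\lambda_y}$ to a shift of the extension by zero of $\exp(\ev)$ from $\Fl_\uD$, where $D_i=\sum_y\lambda_{y,N+1-i}\,y$.
\end{theorem}

For $\cF\in\Shv^W(\cQ_N)$, restrict to the locus where $\kappa_N$ is invertible outside $S$, extend by zero to $\cQ_S$, and write the result as $\cF_S*\Psi$. Up to shifts, the multiplicity spaces of $\cF_S$ are the $\Phi_\uD(\cF)$ with $\uD$ supported on $S$. The functors $\cF\mapsto\cF_S$ are jointly conservative. If $W$ is polynomial of positive degree, a modification of type $W$ at $y\neq x$ creates a zero of $\kappa_N$ at $y$. Hence the restriction maps give
\begin{equation}\label{WC}
(W_C*\cF)_S\cong\bigoplus_{y\in S}W_y\otimes\cF_S.
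\end{equation}

\begin{lemma}\label{detect}
Let $\cF\in\Shv^W(\cQ_N)$ be such that every $\cF_S$ lies in degree zero. Let $\cF'$ be a summand of $W_{1,C}*\cdots*W_{k,C}*\Psi$, where the $W_i$ are polynomial of positive degree. Then $\Hom(\cF,\cF'[i])=0$ for $i<0$, and a morphism $\cF\to\cF'$ is determined by the maps $\cF_S\to\cF'_S$.
\end{lemma}
\begin{proof}
We may take $\cF'$ to be the whole convolution. The stacks $\cQ_S$ with $S=\{x,y_1,\ldots,y_k\}$ form a family over $C^k$. By adjunction for the direct image along $C^k$ and for the Hecke functors in this family,
\[
R\Hom(\cF,\cF')=R\Hom(\cF'',\Psi\boxtimes\bC_{C^k}),
\]
where $\cF''$ has fiber $(W^*_{1,y_1}\otimes\cdots\otimes W^*_{k,y_k}\otimes\cF_S)*\Psi$ over $(y_1,\ldots,y_k)$. Since $\Psi$ is a $*$-extension from the smooth stack $\Fl_0$, this equals $R\Hom(\mathcal N,\bC_{C^k})$. Here $\mathcal N$ is the $!$-direct image of $\cF''\otimes\exp(-\ev)[2\dim\Fl_0]$ along $\Fl_0\times C^k\to C^k$. By Theorem \ref{CS}, the stalks of $\mathcal N$ are the $GL_N^S$-invariants of $W^*_{1,y_1}\otimes\cdots\otimes W^*_{k,y_k}\otimes\cF_S$, which lie in degree zero. So $\mathcal N$ has no morphisms of negative degree to the constant sheaf, and a morphism of degree zero is determined by its stalks.
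\end{proof}

\subsection{Unfolding}
Let $f$ denote the map forgetting $\theta$, on any of the stacks $\cX_m(L)$. For a sheaf $\cG$ on $\cX$, define $\cB_r(\cG)\in\Shv^W(\cQ_r^{\ex})$ and $\Wh(\cG)\in\Shv^W(\cQ_N)$ by
\[
\cB_1(\cG)=f_!\cG,\qquad \varpi_!\cB_{r+1}(\cG)=j^*\cB_r(\cG),\qquad \Wh(\cG)=j^*\cB_N(\cG).
\]
The maps $j_!j^*\to\mathrm{id}$ compose to a morphism of $\Rep(GL_N)$-linear functors
\begin{equation}\label{unfold}
\fp_!\Wh(\cG)\to\fp_!f_!\cG.
\end{equation}
It is an isomorphism if each $\cB_r(\cG)$ vanishes on the locus $\kappa_r=0$. We now compute the $\cB_r(\cG)$ on strata.

Let $m\geq1$, and let $D$ be a divisor that is effective away from $x$. Given a pair $(\bar M,\theta)$ of rank $m-1$, let $\cZ(\bar M)$ be the ind-stack of extensions
\[
0\to L(D)\to M\to\bar M\to0
\]
together with a lift of $\theta$ to an involution of $M$ over $C\setminus x$ that acts by $\epsilon_m$ on $L(D)$. It maps to $\cX_m(L)$. A regular map $s':L(D)\otimes\Omega^{-1}\to\bar M$ pairs with the extension class by Serre duality, giving a function $\langle M,s'\rangle$. For a sheaf $\cG$ on $\cX_m(L)$, let $\partial_D\cG$ be the sheaf on $\cX_{m-1}(L(D)\otimes\Omega^{-1})$ defined by the $!$-direct image whose stalks are
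\begin{equation}\label{derivative}
(\partial_D\cG)_{(\bar M,\theta,s')}=R\Gamma_c\bigl(\cZ(\bar M),\ \cG\otimes\exp(-\langle M,s'\rangle)\bigr).
\end{equation}
It is extended by zero to the locus where $s'$ has a pole.

Call a sheaf $\cG$ on $\cX_m(L)$ \emph{admissible} if the following conditions hold for some $c\geq0$.
\begin{enumerate}
\item[(A1)] On the support of $\cG$, the pole of $\theta$ has order at most $c$, and $\theta s=\epsilon_ms$.
\item[(A2)] Consider the stack of inclusions $(M,\theta,s)\subset(M',\theta,s)$ of points of $\cX_m(L)$ such that $M'/M$ is supported at $x'$, with eigenspaces of any fixed lengths. The two pullbacks of $\cG$ to this stack are isomorphic up to a shift.
\item[(A3)] If $\theta s=\epsilon_ms$ and $s$ vanishes to order at least $c$ at $x$, then the stalks of $\cG$ at $(M,\theta,s)$ and $(M,\theta,0)$ are isomorphic.
\end{enumerate}

\begin{lemma}\label{examples}
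For $P\in\Perf^{\check H}(R)$, the sheaf $\bigoplus_d(P\otimes_R\delta)^d$ is admissible.
\end{lemma}
\begin{proof}
The graded sheaf $P\otimes_R\delta$ is a finite extension of shifts of objects $W*\delta$. Hence the sum is locally finite and (A1) holds.

For (A3), choose $c$ so that all modifications $E'$ involved contain $E(-cx)$. Then the integral computing $W*\delta$ does not change along the affine line spanned by $s$. An extension of constant complexes on a line is constant.

For (A2), suppose the modification at $x'$ changes the degree by $e$. The two pullbacks of $\delta$ agree after translating the grading by $e$ and shifting by $n(e)$. This identification respects the trace maps $\alpha$, which involve only a neighborhood of $x$. The proof of Corollary \ref{delta rigid} shows that the pullbacks are rigid. By Lemma \ref{rigid} they are isomorphic as $R$-modules, and we apply $P\otimes_R$.
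\end{proof}

\begin{lemma}\label{admissible}
Let $\cG$ be an admissible sheaf on $\cX_m(L)$, with $m\geq1$.
\begin{enumerate}
\item Every $\partial_D\cG$ is admissible.
\item If $\cG$ has a nonzero stalk at a point where $s$ is nonzero with divisor $D$, then $\partial_D\cG\neq0$.
\item If $\cG$ has a nonzero stalk at a point where $s=0$, then $\partial_D\cG\neq0$ for effective divisors $D$ of arbitrarily large multiplicity at $x$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\epsilon=\epsilon_m$. Let $\bar M\subset\bar M'$ be a $\theta$-stable modification at $x'$, with quotient $T$. Pulling back extensions defines
\begin{equation}\label{torsor}
\cZ(\bar M')\to\cZ(\bar M).
\end{equation}
Near $x'$ we have $M_{-\epsilon}=\bar M_{-\epsilon}$, while $M_\epsilon$ is an extension of $\bar M_\epsilon$ by $L(D)$. Therefore \eqref{torsor} is a torsor under the vector space $\Ext^1(T_\epsilon,L(D))$. By (A2), the sheaf $\cG$ on the source is pulled back from the target, up to a shift. Both statements hold in families. For a map $s'$ to $\bar M'$, the function $\langle M',s'\rangle$ is affine along the fibers of \eqref{torsor}. Its linear part is Serre dual to the composition of $s'$ with $\bar M'\to T_\epsilon$.

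(1) If $s'$ factors through $\bar M$, the function is pulled back from $\cZ(\bar M)$. Integrating along \eqref{torsor} then gives (A2) for $\partial_D\cG$.

Suppose that the $\epsilon$-component of $s'$ is nonzero. Take $\bar M=\bar M'(-kx')$ with $k$ large. The linear part above is then nonzero, so the integral along each fiber vanishes. Hence $\partial_D\cG$ is supported where $\theta s'=-\epsilon s'=\epsilon_{m-1}s'$. The bound on the pole of $\theta$ passes to quotients, so (A1) holds.

Suppose that $\theta s'=-\epsilon s'$ and that $s'$ vanishes to order at least $c$ at $x$. If $\tilde s$ is a local lift of $s'$ to $M$, then $\frac12(1-\epsilon\theta)\tilde s$ is a lift independent of the choice of $\tilde s$. It is regular at $x$ whenever the pole of $\theta$ has order at most $c$. So on the support of $\cG$ the map $s'$ lifts globally, and $\langle M,s'\rangle=0$. The integrals \eqref{derivative} for $s'$ and for $0$ therefore agree, which is (A3).

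(2) By hypothesis $\cG$ is nonzero on some $\cZ(\bar M)$. By \eqref{torsor} it is nonzero on $\cZ(\bar M')$ for $\bar M'=\bar M(kx')$. Choose $k$ so large that $\Hom(\bar M',L(D+cx))=0$. Then extensions of $\bar M'$ by $L(D)$ have no automorphisms, and each admits at most one lift of $\theta$ with a pole of order at most $c$. So the support of $\cG$ in $\cZ(\bar M')$ injects into the vector space $\Ext^1(\bar M',L(D))$, and the $!$-direct image of $\cG$ to that space is nonzero. Its Fourier transform is the restriction of $\partial_D\cG$ to the space of all regular $s'$, which is thus nonzero.

(3) By (A2), the stalk at $(M(kx'),\theta,0)$ is nonzero for all $k\geq0$. The $\epsilon_m$-eigenspace of $\theta$ has positive rank. So for large $k$ there is a nonzero regular map $s:L\to M(kx')$ into this eigenspace that vanishes at $x$ to any prescribed order. Now apply (A3) and part (2).
\end{proof}

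For a dominant sequence $\uD$ of length $r$, put
\[
\partial_\uD=\partial_{D_r-D_{r-1}}\cdots\partial_{D_2-D_1}\partial_{D_1}.
\]
When $r=N$, let $\cZ_\uD$ classify a point of $\Fl_\uD$ with an involution $\theta$ over $C\setminus x$ that preserves the flag and acts by $(-1)^{N-i}$ on $E_i/E_{i-1}$. It maps to $\cX$ by taking $s=\kappa_1$.

\begin{proposition}\label{formula}
Let $\cG$ be an admissible sheaf on $\cX$, and let $\uD$ be dominant of length $r$. If $r<N$, then $\Phi_\uD(\cB_{r+1}(\cG))\cong f_!\partial_\uD\cG$ up to a locally constant shift. If $r=N$, then
\[
\Phi_\uD(\Wh(\cG))\cong\partial_\uD\cG\,[2\dim\Fl_\uD]=R\Gamma_c(\cZ_\uD,\cG\otimes\exp(-\ev))[2\dim\Fl_\uD].
\]
These isomorphisms are functorial in $\cG$.
\end{proposition}
\begin{proof}
We use induction on $r$, the case $r=0$ being the definition of $\cB_1$. Put $\uD'=(D_1,\ldots,D_{r-1})$, and let $F$ be the restriction of $\Phi_{\uD'}(\cB_r(\cG))$ to the locus where $s$ has divisor $D_r-D_{r-1}$. This locus is the stack of extensions of a bundle $\bar M$ by $\Omega_r(D_r)$. By Theorem \ref{gaitsgory}(3), the identity $\varpi_!\cB_{r+1}=j^*\cB_r$ says that $F$ is the Fourier transform of $\Phi_\uD(\cB_{r+1}(\cG))$ with kernel $\exp(\langle M,s'\rangle)$. Fourier inversion recovers the latter as the integral of $F\otimes\exp(-\langle M,s'\rangle)$ over extensions, shifted by twice the dimension of the stack of extensions of $\bar M$. For $r=N$ we have $\bar M=0$, and $F$ is $\Phi_\uD(\Wh(\cG))$ itself.

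By induction, $F$ is obtained by integrating $\partial_{\uD'}\cG$ over $\theta$. This sheaf satisfies (A1) by Lemma \ref{admissible}(1), so only involutions acting by $(-1)^{N-r}$ on $\Omega_r(D_r)$ contribute. Such an involution descends to $\bar M$. Integrating first with the induced involution fixed gives \eqref{derivative}. The shifts add up to $2\dim\Fl_\uD$ when $r=N$.
\end{proof}

\subsection{The generic term}
Let $\cK=\Wh(\delta)$. It is a graded $R$-module by Proposition \ref{action}.

\begin{lemma}\label{character}
For dominant $\uD$ of length $N$, the complex $\bigoplus_d\Phi_\uD(\cK^d)$ has one-dimensional total cohomology if $D_1\geq0$, and vanishes otherwise. Moreover $\cK^{(a,b)}=0$ unless $a,b\geq0$, and $\cK^0\cong\Psi[\gamma]$, where
\[
\gamma=\dim\Fl_0+(-1)^{N-1}p(g-1).
\]
\end{lemma}
\begin{proof}
Let $\cZ_\uD^{\mathrm{reg}}\subset\cZ_\uD$ be the preimage of $\Bun^Y$. It is empty unless $D_1\geq0$. Otherwise it classifies two flagged bundles $E_+,E_-$ with prescribed graded pieces, so it is an iterated vector bundle stack. Consecutive graded pieces have opposite signs, so $\ev$ vanishes on it. Proposition \ref{formula} gives the first assertion. In the notation of Theorem \ref{CS}, the stack $\cZ_\uD^{\mathrm{reg}}$ lies in degree $\sum_ye(\lambda_y)$. This has nonnegative entries, and is zero only for $\uD=0$. So $\cK^0\cong\Psi[\gamma]$ with $\gamma=2\dim\Fl_0-2\dim\cZ_0^{\mathrm{reg}}$.

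A pair of indices at distance $k$ contributes $-\chi(\Omega^k)=-(2k-1)(g-1)$ to $\dim\Fl_0$. It contributes to $\dim\cZ_0^{\mathrm{reg}}$ only when $k$ is even. Hence
\[
\gamma-\dim\Fl_0=(g-1)\sum_{k=1}^{N-1}(-1)^k(N-k)(2k-1)=(g-1)\sum_{i=1}^{N-1}(-1)^ii,
\]
and the last sum is $(-1)^{N-1}p$.
\end{proof}

\begin{lemma}\label{surjective}
For all $m$ and $\uD$, the map $\Phi_\uD(\Lambda_m*\cK)\to\Phi_\uD(\cK)$ induced by $\alpha_m$ is split surjective.
\end{lemma}
\begin{proof}
We may assume $D_1\geq0$. Let $d$ be the degree of $\cZ_\uD^{\mathrm{reg}}$. By Lemma \ref{examples} and Proposition \ref{formula}, it suffices to split the pullback of $\alpha_m$ to $\cZ_\uD$ in degree $d$. Its source is the direct image of $\bC[n(d)+2\dim Z_m]$ from the stack of points of $\cZ_\uD$ equipped with a lattice $E\subset E'\subset E(x)$ such that $(E',\theta,s)\in\Bun^{Y,d+e_m}$.

Let $\mathcal U$ be the open substack where $E'/E$ is complementary to $E_{N-m}(x)/E_{N-m}$ in $E(x)/E$. There $E_{N-m}$ is saturated in $E'$, and so is preserved by $\theta$ also at $x$. Hence $\theta$ preserves $E=E'(-x)+E_{N-m}$. Thus $\mathcal U$ lies over $\cZ_\uD^{\mathrm{reg}}$, and its fibers are the spaces of $\theta$-stable complements. The quotient $E/E_{N-m}$ has eigenspaces of ranks $\lceil m/2\rceil$ and $\lfloor m/2\rfloor$, so these fibers are affine spaces, open and dense in $Z_m$. The trace map for $\mathcal U\to\cZ_\uD^{\mathrm{reg}}$ is therefore an isomorphism. It factors through $\alpha_m$ by extension by zero, which gives the splitting.
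\end{proof}

\begin{proposition}\label{generic}
There is an isomorphism of graded $R$-modules $\cK\cong\Sym(V_C)*\Psi[\gamma]$.
\end{proposition}
\begin{proof}
The sheaves $f_!\delta$ and $\cK$ are supported where there are no poles, so they do not depend on $x$. The trace map $\alpha$ is defined in the same way when the point $x$ varies over $C$. Take its adjoint $\delta\to V*\delta$ in this family, forget $\theta$, and push forward along $C$. We obtain a map $f_!\delta\to V_C*f_!\delta$, and by Theorem \ref{gaitsgory} a map
\[
\beta:\cK\to V_C*\cK.
\]
Its composition with $V_C\to V_y$ is adjoint to the action of $V^*$ at $y$. The actions at two distinct points commute, because both compositions are the trace along a product of two cycles. By Proposition \ref{action}, the cohomology $H^*(\cK_S)$ is thus a $GL_N^S$-equivariant module over $R_S=\bigotimes_{y\in S}R$.

Let $J$ be the restricted dual of $H^*(\cK_S)$. By Lemma \ref{character} and \eqref{littlewood}, $J$ and $R_S$ are isomorphic multiplicity free representations of $GL_N^S$. Let $u\in J$ be the invariant vector dual to $\cK^0_S$. We claim that $u$ generates $J$ freely. It suffices to show that its annihilator $I$ is zero.

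If $I\neq0$, let $I'$ be a minimal prime over $I$. It is stable under the connected group $GL_N^S$, so it contains a highest weight vector. Being prime, it contains the highest weight vector of $\Lambda_m$ in some tensor factor $y$, and hence all of that copy of $\Lambda_m$. Since $I'$ is an associated prime of $R_S/I\subset J$, this copy of $\Lambda_m$ annihilates a nonzero element of $J$. But $\Lambda_m\otimes H^*(\cK_S)\to H^*(\cK_S)$ is surjective, by Lemma \ref{surjective} and Proposition \ref{action} applied at $y$. This contradiction proves the claim. In particular, $\cK_S[-\gamma]$ lies in degree zero.

Define $\phi:\cK\to\Sym(V_C)*\cK^0$ in degree $(a,b)$ by iterating $\beta$ a total of $a+b$ times and projecting to $\Sym^{a+b}(V_C)*\cK^0$. By \eqref{WC}, the target of $\phi_S$ is $R_S^\vee\otimes\cK_S^0$, where $R_S^\vee=\Sym(V^{\oplus S})$ is the graded dual of $R_S$. The map $\phi_S$ is the transpose of $R_S\to J$, $r\mapsto ru$. So it is an isomorphism of $R_S$-modules for every $S$, and $\phi$ is an isomorphism. By Lemma \ref{detect}, $\phi$ commutes with the action of $V^*$ at $x$, and $\Sym(V_C)*\Psi$ is rigid. Lemma \ref{rigid} completes the proof.
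\end{proof}

\subsection{The degenerate terms}

\begin{proposition}\label{degenerate}
The map $\fp_!\cK\to\bP$ of \eqref{unfold} becomes an isomorphism after applying $R/\fm\otimes_R$.
\end{proposition}
\begin{proof}
Let $\cG=\bigoplus_d(R/\fm\otimes_R\delta)^d$, which is admissible by Lemma \ref{examples}. The Koszul resolution gives $R/\fm\otimes_RR^\vee\cong\det V^*[\dim V]$, on which $GL_N$ acts by $\det^{-N}$. By Proposition \ref{generic}, the factor of $GL_N^S$ at $x$ acts on $\Wh(\cG)_S$ by this character. Proposition \ref{formula} then shows the following: if $\uD$ has length $N$ and $\partial_\uD\cG\neq0$, every $D_i$ has multiplicity $-N$ at $x$.

Suppose that $\cB_{r+1}(\cG)$ does not vanish on the locus $\kappa_{r+1}=0$, for some $0\leq r<N$. By Proposition \ref{formula}, there is a dominant $\uD$ of length $r$ such that $\partial_\uD\cG$ has a nonzero stalk with $s=0$. By Lemma \ref{admissible}(3), we can extend $\uD$ by a divisor $D_{r+1}$ of positive multiplicity at $x$ while keeping $\partial_\uD\cG\neq0$. Repeated use of Lemma \ref{admissible} extends it further to a dominant sequence of length $N$ with $\partial_\uD\cG\neq0$. This contradicts the previous paragraph. Hence \eqref{unfold} is an isomorphism for $\cG$.
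\end{proof}

\begin{theorem}\label{completion}
There is an isomorphism of graded objects of $\Dmod(\Bun_G)$
\[
\bP\cong\lim_k\ R/\fm^k\otimes_R\bigl(\Sym(V_C)*\cW\bigr)[\gamma],
\]
compatible with the action of $\Pf$.
\end{theorem}
\begin{proof}
Propositions \ref{generic} and \ref{degenerate} provide a map of $R$-modules $\Sym(V_C)*\cW[\gamma]\to\bP$ that becomes an isomorphism after applying $R/\fm\otimes_R$. Each $R/\fm^k$ is a finite extension of modules $W\otimes R/\fm$, so the map induces an isomorphism of the two towers. It commutes with $\Pf$, which acts through the modules $R/\fm^k$. Now apply Proposition \ref{complete}.
\end{proof}

\section{Spectral side}

\subsection{Dual varieties and $L$-sheaves}
The variety $\check X$ is the open subset $\{\Pf\neq0\}$ of $\check Y=V$. For $q=p$, this subset consists of an arbitrary vector and a nondegenerate bivector. For $q=p+1$, it consists of a bivector of rank $2p$ and a vector outside its support, so it is a single orbit with stabilizer $\Sp_{2p}$.

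The stack $\Loc$ is quasi-compact and quasi-smooth \cite{AG}. So $\omega_{\Loc}$ is a shifted line bundle, and perfect complexes on $\Loc$ are bounded. A representation $W$ gives a vector bundle $W_x$ on $\Loc$, and we let $\Rep(GL_N)$ act by tensoring with these bundles. Let $V_C$ be the perfect complex with fiber $R\Gamma_{\mathrm{dR}}(C,V_\sigma)$ at $\sigma$, placed in degrees $0,1,2$. Evaluation gives $V_C\to V_x$, and we have
\[
\Loc^{\check Y}=\operatorname{Spec}_{\Loc}A,\qquad A=\Sym(V_C^*).
\]
The algebra $A$ is connective. The map $R\to A$ defines a closed embedding of $\Loc^{\check Y}$ into the total space of $V_x$, because a flat section is determined by its value at $x$.

In this section $\cL_{\check Y}$ and $\cL_{\check X}$ denote the direct images of the dualizing complexes in $\IndCoh(\Loc)$, before projection to nilpotent singular support. The action of $\mathbb G_m^2$ makes them graded objects, and evaluation at $x$ makes them $R$-modules. A flat section lies in $\check X$ if and only if its value at $x$ does. Therefore
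\begin{equation}\label{spectral localize}
\cL_{\check X}\cong\cL_{\check Y}[\Pf^{-1}].
\end{equation}

\subsection{$L$-sheaves as completions}

\begin{proposition}\label{spectral}
There is an isomorphism of graded objects of $\IndCoh(\Loc)$
\[
\cL_{\check Y}\cong\lim_k\ R/\fm^k\otimes_R\bigl(\Sym(V_C)\otimes\omega_{\Loc}\bigr),
\]
compatible with the action of $\Pf$.
\end{proposition}
\begin{proof}
For each $n$, the subcategories $\IndCoh^{\geq n}$ and $\QCoh^{\geq n}$ are equivalent and closed under limits \cite{Ga2}. So we may compute with quasi-coherent complexes, provided our towers are uniformly bounded below.

For a bounded complex $P$ of $\check H$-equivariant $R$-modules, consider the graded internal Hom
\[
F(P)=\mathcal Hom_R(A,P\otimes\omega_{\Loc}).
\]
Since $A$ is connective, $F(P)$ has a lower bound that depends only on that of $P$. The functor $F$ commutes with tensoring by perfect $R$-modules. Put $\omega_R=R\otimes\det V^*[\dim V]$. Duality for the closed embedding above gives $F(\omega_R)=\cL_{\check Y}$. Since $R^\vee$ is coinduced from $\bC$, we also have
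\[
F(R^\vee)=\mathcal Hom_{\mathcal O}(A,\omega_{\Loc})=\Sym(V_C)\otimes\omega_{\Loc}.
\]

The local cohomology of $\omega_R$ at the origin is $R^\vee$. The resulting map $R^\vee\to\omega_R$ becomes an isomorphism after applying $R/\fm^k\otimes_R$. Hence the tower in the proposition is $F(\omega_R/\fm^k\omega_R)$, which is uniformly bounded below. In each weight, $\omega_R/\fm^k\omega_R$ agrees with $\omega_R$ for large $k$. Internal Hom commutes with limits, so the limit is $F(\omega_R)$. All the maps used are $R$-linear.
\end{proof}

\section{Main results}

\subsection{The geometric Langlands equivalence}\label{sect:GL}
We use the following form of the main theorem of \cite{GLC}. The half-twist appearing there is trivialized by our choice of $\Omega^{1/2}$.

\begin{theorem}[\cite{GLC}]\label{GLC}
The Hecke action of $\Rep(\check G)_{\mathrm{Ran}}$ on $\Dmod(\Bun_G)$ factors through an action of $\QCoh(\Loc)$. There is a $\QCoh(\Loc)$-linear equivalence
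\[
\bL:\Dmod(\Bun_G)\cong\IndCoh_{\Nilp}(\Loc)
\]
that takes the Whittaker sheaf to a shift of the structure sheaf.
\end{theorem}

Composing with $\sigma\mapsto\sigma^*$ if necessary, we match the convention for modifications in Section \ref{sect:stacks}. Tensoring with a shift of $\omega_{\Loc}$, we normalize $\bL$ so that the global conjecture holds for the Whittaker period:
\begin{equation}\label{normalization}
\bL(\cW[\dim\Fl_0])\cong\omega_{\Loc}[-(g-1)N^2].
\end{equation}
The projection $\IndCoh(\Loc)\to\IndCoh_{\Nilp}(\Loc)$ is right adjoint to the inclusion. It is $\QCoh(\Loc)$-linear and preserves both limits and colimits \cite{AG}. So \eqref{spectral localize} and Proposition \ref{spectral} hold for the projected $L$-sheaves as well, and we use the same notation for them.

\subsection{Global duality for linear and Bump--Friedberg periods}

\begin{theorem}\label{main}
For every $d=(a,b)\in\bZ^2$ there are isomorphisms in $\IndCoh_{\Nilp}(\Loc)$
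\begin{align*}
\bL\bigl(\cP^d_Y[\dim\Bun_K]\bigr)&\cong\cL^d_{\check Y}[\eta a-(g-1)\dim\Sp_{2p}],\\
\bL\bigl(\cP^d_X[\dim\Bun_K]\bigr)&\cong\cL^d_{\check X}[\eta a-(g-1)\dim\Sp_{2p}].
\end{align*}
The direct sum over $d$ of the second isomorphism is Theorem \ref{intro main}.
\end{theorem}
\begin{proof}
The equivalence $\bL\circ\mathsf s$ intertwines our Hecke action with tensor product on $\Loc$. It preserves limits, and it agrees with $\bL$ on $\cW$, which is supported in degree zero. Theorem \ref{completion}, Proposition \ref{spectral} and \eqref{normalization} therefore give
\[
\bL(\mathsf s\,\bP)\cong\cL_{\check Y}[\gamma-\dim\Fl_0-(g-1)N^2],
\]
compatibly with $\Pf$. We have $\dim\Bun_K=(g-1)(p^2+q^2)$. By Lemma \ref{character},
\begin{align*}
\gamma-\dim\Fl_0-(g-1)N^2+\dim\Bun_K&=(g-1)\bigl((-1)^{N-1}p-2pq\bigr)\\
&=-(g-1)p(2p+1).
\end{align*}
Together with \eqref{regrade}, this proves the first isomorphism. To obtain the second, invert $\Pf$ and apply Corollary \ref{localize} and \eqref{spectral localize}.
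\end{proof}

\begin{remark}\label{hecke}
Let $N=2$, and take the fiber of $\Pf$ in degree $(a,0)$. On the constructible side this imposes $s(x)\neq0$. Since $b=0$, the map $s:\Omega^{1/2}\to E_-$ is then an isomorphism. We obtain the Hecke period sheaf, the direct image along $L\mapsto\Omega^{1/2}\oplus L$. On the spectral side we obtain the dualizing complex of the derived zero locus of $\Pf$ in $\Loc^{\check Y}$. This locus is finite over $\Loc^{\mathbb A^2}$, and the part of its structure sheaf with $b=0$ is the structure sheaf of $\Loc^{\mathbb A^2}$. By duality, the part of its dualizing complex with $b=0$ is $\omega_{\Loc^{\mathbb A^2}}$. So $\bL$ takes the Hecke period sheaf to $\cL_{\mathbb A^2}$, with the shifts of Theorem \ref{main}. This is the isomorphism that \cite{FW} reduces to an extension problem.
\end{remark}

\subsection{Periods of Hecke eigensheaves}
For a local system $\sigma$, let $i_\sigma:\operatorname{Spec}\bC\to\Loc$ be the corresponding point. Let $\Aut_\sigma$ be the D-module that $\bL$ takes to the projection of $i_{\sigma*}\bC$. It is a Hecke eigensheaf with eigenvalue $\sigma$.

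\begin{corollary}\label{eigen}
Let $\sigma$ be irreducible, and let $d=(a,b)$. Then $R\Gamma(\Bun_K^d,\iota_d^!\Aut_\sigma)=0$ unless $q=p$ and $\sigma$ admits a flat symplectic form. In that case, up to a shift,
\[
R\Gamma(\Bun_K^d,\iota_d^!\Aut_\sigma)\cong\wedge^aH^1(C,\sigma)\otimes\Sym\bigl(H^1(C,\wedge^2\sigma)[-1]\oplus\bC[-2]\bigr).
\]
\end{corollary}
\begin{proof}
The left side is $R\Hom(\cP_X^d,\Aut_\sigma)$. An irreducible local system has no nonzero nilpotent flat endomorphism, so $\IndCoh_{\Nilp}=\QCoh$ over the open substack of such local systems. By Theorem \ref{main} and adjunction, the left side is dual to $i_\sigma^*\cL^d_{\check X}$, up to a shift.

Over this open substack $\Loc^{\check X}$ is empty if $q=p+1$. Suppose $q=p$. Since $H^0(C,\sigma)=H^2(C,\sigma)=0$, the map $\Loc^{\check X}\to\Loc_{\Sp_{2p}}$ is quasi-smooth there. So $\omega_{\Loc^{\check X}}$ is the shifted determinant of the cotangent complex. The fiber over $\sigma$ is the open subset $\{\Pf\neq0\}$ of the derived vector space $R\Gamma_{\mathrm{dR}}(C,V_\sigma)$. It is empty unless $\sigma$ is symplectic. In that case $H^0(C,\wedge^2\sigma)$ and $H^2(C,\wedge^2\sigma)$ are lines, and the fiber is
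\[
\mathbb G_m\times\operatorname{Spec}\Sym\bigl(H^1(C,\sigma)^*[1]\oplus H^1(C,\wedge^2\sigma)^*[1]\oplus\bC[2]\bigr).
\]
The restriction of $\omega_{\Loc^{\check X}}$ is free of rank one, with a generator whose first weight is $\dim H^1(C,\sigma)$. Fixing the second weight removes the factor $\mathcal O(\mathbb G_m)$, and fixing the first selects $\wedge^aH^1(C,\sigma)$. The formula follows by base change and dualizing, since $H^1(C,\sigma)$ is self-dual.
\end{proof}

\end{document}
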